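\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAp}{Theorem A$'$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{conj}{Conjecture}
\newtheorem*{pbm}{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\reg}{Reg}
\DeclareMathOperator{\GL}{GL}
\def\A{\mathbb A}
\def\P{\mathbb P}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\LL{\mathbb L}
\def\Qb{\overline{\mathbb Q}}
\def\O{\mathcal O}
\def\cA{\mathcal A}
\def\cI{\mathcal I}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cT{\mathcal T}
\def\cW{\mathcal W}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Dynamical Manin-Mumford in arbitrary dimension]
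{The dynamical Manin-Mumford problem for anti-integrable H\'enon maps in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(x,y)=(P(x)-Ay,x)$ be a H\'enon map of $\A^{2N}$. We conjecture that a subvariety $Y$ contains a Zariski dense set of periodic points exactly when its diagonal copy lies in a subvariety of dimension $2\dim Y$ that is periodic under $f\times f^{-1}$.

We prove this conjecture and its Bogomolov version, for subvarieties of every dimension, when $f$ has algebraic coefficients and is anti-integrable at one finite place. If moreover $f$ has no non-trivial periodic subvariety, the only non-trivial examples are the fixed loci of time-reversing involutions, as Dujardin and Favre predicted in the plane.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This article deals with the following question in dimension greater than two.

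\begin{pbm}
Given a polynomial automorphism $f$ of an affine space, determine the irreducible subvarieties in which the periodic points of $f$ are Zariski dense.
\end{pbm}

Its model is M.~Raynaud's theorem on torsion points of abelian varieties \cite{Ra}. A version for polarized endomorphisms was proposed by S.-W.~Zhang \cite{Zh} and amended in \cite{GTZ}. It has been settled for split maps \cite{GNY}, for lifts of Frobenius \cite{Xie}, for very general maps \cite{Fa} and, under a hypothesis at infinity, for regular polynomial maps of the plane \cite{DFR}. See \cite{GT,JY} for recent uniform results.

For automorphisms the question was raised by R.~Dujardin and C.~Favre \cite{DF}. They observed that if an involution conjugates a plane H\'enon map to its inverse, then its curve of fixed points carries infinitely many periodic points. They conjectured that, up to iteration, there is no other example, and proved that there is none when the Jacobian has modulus different from $1$. Their conjecture has just been established by T.~Gauthier and Y.~Zhang \cite{GZ}.

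We know of no published classification in higher dimension. Both \cite{DF} and \cite{GZ} rest on a comparison of the forward and backward Green functions along the curve. In higher dimension this cannot be enough, because the two functions agree on \emph{every} subvariety of the fixed locus of a reversing involution.

\medskip

By a \emph{H\'enon map} of $\A^{2N}$ of degree $d\ge2$ we mean an automorphism
\[
f(x,y)=(P(x)-Ay,\;x),\qquad x,y\in\A^N,
\]
where $A\in\GL_N$ and $P:\A^N\to\A^N$ is a polynomial map whose top-degree part $P_d$ vanishes only at the origin. These maps are regular in the sense of N.~Sibony \cite{Si}. They include products and coupled lattices of plane H\'enon maps of degree $d$, as well as many symplectic maps.

Let us call an irreducible subvariety $Y\subset\A^{2N}$ \emph{special} if
\[
\Delta_Y=\{(z,z),\ z\in Y\}
\]
is contained in a subvariety $\Gamma$ of dimension at most $2\dim Y$ which is periodic under $F=f\times f^{-1}$. A periodic subvariety is special, with $\Gamma=Y\times Y$. So is a \emph{mirror}, that is, the $N$-dimensional fixed locus of a polynomial involution $\sigma$ with $\sigma f^m\sigma=f^{-m}$ for some $m\ge1$: take for $\Gamma$ the graph of $\sigma$. Products of these examples are special too.

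\begin{conj}\label{conj}
The periodic points of a complex H\'enon map of $\A^{2N}$ are Zariski dense in an irreducible subvariety $Y$ if and only if $Y$ is special.
\end{conj}

For $N=1$ this is the theorem of Gauthier and Zhang. We shall prove it for all $N$ under a degeneracy assumption at a single place, much as W.~Gubler treated the geometric Bogomolov conjecture for totally degenerate abelian varieties \cite{Gu}.

A H\'enon map over $\Qb$ will be called \emph{anti-integrable} at a finite place $v\nmid d$ if, after an affine conjugacy,
\begin{itemize}
\item $A$ and $A^{-1}$ are $v$-integral;
\item $P=c^{-1}Q$, where $|c|_v<1$ and $Q$ is $v$-integral;
\item the reduction of $Q_d$ vanishes only at the origin, and the reduction of $Q$ has only simple zeros.
\end{itemize}
The word is borrowed from Aubry and Abramovici \cite{AA}. The condition is $v$-adically open, and it allows $f$ to have symmetries, factors and periodic subvarieties. For instance it holds for any coupled lattice $P_i=x_i^d+R_i(x)+b_i$ with $\deg R_i<d$, provided $A^{\pm1}$ and the $R_i$ are $v$-integral and $|b_1|_v=\dots=|b_N|_v>1$.

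\begin{thmA}
Let $f$ be a H\'enon map of $\A^{2N}$ defined over $\Qb$ and anti-integrable at some place. Then the periodic points of $f$ are Zariski dense in an irreducible subvariety $Y$ if and only if $Y$ is special.
\end{thmA}

Periodic points are algebraic, and they are the zeros of a canonical height $h$ constructed by S.~Kawaguchi \cite{Ka} and C.-G.~Lee \cite{Lee}. The main implication of Theorem~A is thus contained in the following Bogomolov-type statement.

\begin{thmAp}
Let $f$ be as in Theorem~A, and let $Y$ be an irreducible subvariety defined over $\Qb$ that is not special. Then $\{z\in Y(\Qb),\ h(z)\le\e\}$ is not Zariski dense in $Y$ for some $\e>0$.
\end{thmAp}

Here is an outline of the proof. As in \cite{GZ} we follow the orbit of $\Delta_Y$ under $F$. Let $Z$ be its Zariski closure and $k=\dim Y$. Assuming that $Y$ has a dense set of small points, we must show that $\dim Z=2k$. Whereas Gauthier and Zhang use B\"ottcher coordinates at infinity, we work on the $v$-adic set $K$ of bounded orbits, which is a horseshoe.

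The first step relies on equidistribution, in the tradition of \cite{SUZ}. It shows that $\Delta_Y$ meets $K$ in as large a set as its dimension permits. Zooming in by the dynamics, as is done at a saddle point in \cite[\S4]{DF}, we obtain foliations of the unstable manifolds of $Z$ by parallel $k$-planes with the same property.

The second step shows that these foliations are rigid. A leaf can be recognized from the positions of its neighbors at each scale, because a set whose cardinality is a power of $d$ is preserved by no non-zero translation in characteristic $p\nmid d$. This plays the role of Levin's theorem on local symmetries of Julia sets \cite{Le}. With a $p$-adic form of Journ\'e's lemma \cite{Jo}, we deduce that $\Delta_Y$ has contact of infinite order with the stable set of a leaf. Its iterates therefore visit few pieces of the horseshoe.

In the last step a determinant argument \emph{\`a la} Bombieri-Pila \cite{BP} converts this count into varieties of dimension $2k$ and subexponential degree containing the iterates of $\Delta_Y$. These varieties are unique, which forces them to coincide with the components of $Z$.

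\medskip

In the absence of periodic subvarieties, we recover the conjecture of Dujardin and Favre in its original form.

\begin{thmB}
Let $f$ be as in Theorem~A, and suppose that its only irreducible periodic subvarieties are points and $\A^{2N}$. Then an irreducible subvariety with a Zariski dense set of periodic points is a point, a mirror, or $\A^{2N}$.
\end{thmB}

\begin{corC}
Fix $A$ and $P$ over $\Qb$ as in the definition of H\'enon maps, with $P$ having simple zeros, and put $f_t(x,y)=(tP(x)-Ay,x)$. There is a finite set of primes $S$ such that Conjecture~\ref{conj} holds for $f_t$ whenever $t\in\Qb$ is not an $S$-integer.

If $P$ belongs to a suitable dense Zariski open set, then $S$ can be chosen so that the conclusion of Theorem~B also holds for these maps.
\end{corC}

We do not prove Conjecture~\ref{conj} in general. Our method says nothing about maps with everywhere good reduction, and we do not treat transcendental coefficients.

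\begin{center}$\diamond$\end{center}

Heights, degrees and the geometry of the horseshoe are described in \S\ref{sec:prel}. In \S\ref{sec:equi} we draw the consequences of equidistribution and reduce matters to Theorem~\ref{thm:sym}, whose proof occupies \S\S\ref{sec:fol}--\ref{sec:end}. The statements above are deduced from it in \S\ref{sec:special}.

\section{H\'enon maps over global and local fields}\label{sec:prel}

Subvarieties are irreducible, and all algebraic objects are defined over a number field $\LL$. Vector spaces carry the maximum norm. For $z\in\A^{2N}$ we write $f^n(z)=(x_n,x_{n-1})$, so that
\begin{equation}\label{eq:rec}
x_{n+1}+Ax_{n-1}=P(x_n),\qquad n\in\Z .
\end{equation}
Reversing time replaces $(P,A)$ by $(A^{-1}P,A^{-1})$, so every statement about $f$ has a counterpart for $f^{-1}$. Anti-integrability is assumed from \S\ref{ss:horse} on.

\subsection{Heights and measures}
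We recall from \cite{Ka,Lee} that for every place $w$ the limits $G_w^\pm=\lim d^{-n}\log^+|f^{\pm n}|_w$ exist, and that
\begin{equation}\label{eq:green}
\log^+|f^n(z)|_w=\max\{d^nG_w^+(z),\,d^{-n}G_w^-(z)\}+O(1).
\end{equation}
The error is bounded uniformly in $n\in\Z$ and $z$, and is zero for almost all $w$. The functions $G_w=\max\{G_w^+,G_w^-\}$ define a semi-positive adelic metric on $\O_{\P^{2N}}(1)$. The associated height $h$ is non-negative, and its zeros in $\A^{2N}$ are the periodic points. In particular each $f^n$, $n\ne0$, has finitely many fixed points.

We say that a subvariety $X$ is \emph{small} if $X\cap\{h<\e\}$ is Zariski dense in $X$ for all $\e>0$. Given a finite place $v$, let $\mu_X$ be the Monge-Amp\`ere measure \cite{CL} of $G_v$ on the Berkovich analytification of $X$, divided by $\deg X$. This probability measure charges no proper subvariety \cite{CLT}. By Yuan's theorem \cite{Yu}, if $z_i\in X(\Qb)$ eventually leaves every proper subvariety of $X$ and $h(z_i)\to0$, then the Galois orbits of the $z_i$ equidistribute to $\mu_X$. For small $X$ it follows that $\mu_X$ is supported in $\{G_v=0\}$, and that $f_*\mu_X=\mu_{f(X)}$.

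\subsection{Two lemmas on degrees}
Let $H_X(D)$ be the dimension of the space of restrictions to $X$ of polynomials of degree at most $D$. With $e=\dim X$, one has
\begin{equation}\label{eq:hilb}
\binom{D+e}{e}\le H_X(D)\le \deg X\cdot\binom{D+e}{e},
\end{equation}
the upper bound being due to M.~Chardin \cite{Ch}.

For $n\ge0$, give the weight $d^n$ to the coordinates of $x_n$ and of $x_{-1-n}$. This is their degree as functions of $z$. A monomial in these coordinates is \emph{reduced} if it has degree at most $N(d-1)$ in each vector $x_n$.

\begin{lem}\label{lem:mono}
Every polynomial of degree at most $D$ on $\A^{2N}$ is a linear combination of reduced monomials of weight at most $D$.
\end{lem}

\begin{proof}
The components of $P_d$ form a regular sequence, so their ideal contains all forms of degree $>N(d-1)$. In a monomial that is not reduced we can thus make $P_d(x_n)$ appear, and then eliminate it by \eqref{eq:rec}. This lowers the number of factors and does not raise the weight.
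\end{proof}

\begin{lem}\label{lem:growth}
If $\deg f^n(X)=d^{o(n)}$ along some sequence $n\to+\infty$, then $\deg f^n(X)$ is bounded for $n\ge0$.
\end{lem}

\begin{proof}
Fix a prime divisor on a normal projective model of $X$. Let $p_n\ge0$ be the order of the pole of $x_n$ along it, and $q_n=\max\{p_n,p_{n-1}\}$. By \eqref{eq:rec} we have $q_{n\pm1}\le dq_n$. Moreover $q_{n+i}=d^iq_n$ for all $i\ge0$ if $p_n\ge p_{n-1}$, and $q_{n-i}=d^iq_n$ otherwise. Hence $q_n=\max\{\alpha d^n,\beta d^{-n}\}$ for some $\alpha,\beta\ge0$.

Now choose a model on which the maps $f^n$, $|n|\le T$, are morphisms to $\P^{2N}$, and let $D_n$ be the pull-back by $f^n$ of the hyperplane at infinity. The nef divisor $D'_n=d^{n-T}D_T+d^{-n-T}D_{-T}$ satisfies $D_n\le D'_n\le 2D_n$. Since $\deg f^n(X)=D_n^e$, expanding $(D'_n)^e$ gives numbers $m_i\ge0$ with
\[
\deg f^n(X)\le\sum_{i=0}^e m_i\,d^{(2i-e)n}\le 2^e\deg f^n(X),\qquad |n|\le T.
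\]
The $m_i$ are bounded by $2^e\deg X$. Letting $T\to\infty$ along a subsequence, we get such inequalities for all $n$. The hypothesis then forces $m_i=0$ for $2i>e$.
\end{proof}

\subsection{The horseshoe}\label{ss:horse}
We now suppose that $P=c^{-1}Q$ is anti-integrable at $v$, and put $\rho=|c|<1$. Let $\Omega$ be the completed algebraic closure of the local field $\LL_v$, with ring of integers $\O$ and residue field $\kappa$, of characteristic $p\nmid d$. A bar denotes reduction. The zero set $\cA\subset\kappa^N$ of $\bar Q$ has $d^N$ elements, which we may assume to be rational over the residue field of $\LL_v$. The description below is the usual one for a horseshoe; see \cite{ADP} for the plane.

On the residue class of $a\in\cA$, the map $Q$ has an inverse $\psi_a$ given by integral power series. Fix a word $(a_n)_{i\le n<j}$ in $\cA$, and $x_{i-1},x_j\in\O^N$. By the contraction principle, the equations
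\[
x_n=\psi_{a_n}\big(c(x_{n+1}+Ax_{n-1})\big),\qquad i\le n<j,
\]
have a unique integral solution, given by integral power series in $(x_{i-1},x_j)$. The same holds when $i$ or $j$ is infinite. The difference $(\delta_n)$ of two solutions satisfies
\[
\delta_n=cM_n^{-1}(\delta_{n+1}+A\delta_{n-1}),\qquad M_n\in\GL_N(\O),\quad \bar M_n=D\bar Q(a_n),
\]
so that $|\delta_n|\le\max\{\rho^{j-n}|\delta_j|,\rho^{n-i+1}|\delta_{i-1}|\}$. On the other hand, $|x_n|>1$ implies $\max|x_{n\pm1}|\ge|x_n|^d/\rho>|x_n|$. These remarks have the following consequences.

\smallskip
\noindent\emph{Coding.} The set $K\subset\Omega^{2N}$ of points with bounded orbit is a compact subset of $\LL_v^{2N}$. The symbols $a_n(z)=\bar x_n$ identify it with $\cA^\Z$. We call $(a_n)_{n<0}$ the \emph{past} of $z$ and $(a_n)_{n\ge0}$ its \emph{future}. The point with the past of $z$ and the future of $z'$ is denoted by $[z,z']$.

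\smallskip
\noindent\emph{Boxes.} The map $\phi_n=(x_n,x_{-1-n})$ extends to an endomorphism of $\P^{2N}$ of degree $d^n$. The set $\{|\phi_n|\le1\}$ is a disjoint union of closed balls of radius $\rho^n$ indexed by the words $(a_i)_{-n\le i<n}$. We call them \emph{boxes of level $n$}, and write $B_n(z)$ for the one containing $z$. Once a box is rescaled to unit size, $\phi_n$ is an analytic isomorphism from it onto $\O^{2N}$, whose reduction is affine and block diagonal. With $\gamma=|\log\rho|/(d-1)$ we have
\begin{equation}\label{eq:trunc}
\max\{G_v,\,d^{-n}\gamma\}=d^{-n}(\log^+|\phi_n|+\gamma).
\end{equation}
Indeed $|x_i|\le\max\{1,|\phi_n|\}$ for $-n\le i<n$, and if say $|x_n|=|\phi_n|>1$, then $|x_{i+1}|=|x_i|^d/\rho$ for all $i\ge n$.

\smallskip
\noindent\emph{Invariant manifolds.} For $z\in K$, the solutions with the same past as $z$ form the local unstable manifold $W^u(z)$, which is parameterized by $x_0\in\O^N$. Similarly we get $W^s(z)$, and $W^u(z)\cap W^s(z')=\{[z,z']\}$. The tangent spaces $E^u_z$ and $E^s_z$ reduce to $\kappa^N\times0$ and $0\times\kappa^N$. They are Lipschitz functions of $z\in K$, since the slope $S$ of $E^s$ solves $S(z)=c\,(DQ(x_0)-cS(fz))^{-1}A$.

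We identify $E^u_z$ with $\Omega^N$ through $x_0$. Then $Df^n|_{E^u_z}=c^{-n}M^n(z)$, where $M^n(z)\in\GL_N(\O)$ is defined over $\LL_v$ and reduces to $D\bar Q(a_{n-1})\cdots D\bar Q(a_0)$. The \emph{cylinder} $C_j(z)=f^{-j}W^u(f^jz)$ is the ball of radius $\rho^j$ about $z$ in $W^u(z)$.

\smallskip
\noindent\emph{Linear charts.} On $W^u(z)$, the terms of order $\ge2$ of $f^{-1}$ have coefficients of norm at most $\rho^2$. Therefore
\[
\xi_z(z')=\lim_{n\to\infty}c^{-n}M^n(f^{-n}z)\,(x'_{-n}-x_{-n})
\]
converges uniformly in $z$ and $z'$. It is an analytic isometry $W^u(z)\to\O^N$ with $|\xi_z(z')-(x'_0-x_0)|\le\rho|x'_0-x_0|^2$, and $\xi_{f^jz}\circ f^j=c^{-j}M^j(z)\xi_z$ on $C_j(z)$. In particular
\begin{equation}\label{eq:res}
\overline{c^{-j}\xi_z(z')}=\bar M^j(z)^{-1}\big(a_j(z')-a_j(z)\big)\qquad\text{for } z'\in K\cap C_j(z).
\end{equation}
For $z'\in K\cap W^u(z)$ we have $\xi_{z'}=\Theta_{z,z'}(\xi_z-\xi_z(z'))$, where
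\[
\Theta_{z,z'}=\lim_{n\to\infty} M^n(f^{-n}z')\,M^n(f^{-n}z)^{-1}
\]
is continuous in $(z,z')$ and reduces to the identity.

\subsection{Trees and leaves}
Let $S$ be a subset of a closed ball of radius $\rho^n$ in $\Omega^e$. We call $S$ a \emph{tree} if the following holds in each ball $B$ of radius $\rho^j$, $j\ge n$: once $B$ is rescaled to $\O^e$, the reduction of $S\cap B$ lies in a finite set cut out by equations of degree $\le d$, and two points of $S\cap B$ with the same reduction are at distance at most $\rho$.

By B\'ezout's theorem, $S\cap B$ then meets at most $d^{ei}$ balls of radius $\rho^{j+i}$. If equality holds, $S$ is \emph{full to depth $i$} in $B$. It is \emph{full} if this is so for all $i$.

There are two basic examples. First, if $X$ is smooth at $y\in K$ and $B$ is a small box around $y$, then $X\cap B$ projects isometrically onto a ball of $T_yX$. For each box $B'\subset B$ of level $j$ meeting $X$, the disc $\phi_j(X\cap B')$ reduces to an affine subspace. So $K\cap X\cap B$ is a tree.

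Second, for $z\in K$ and a subspace $V\subset E^u_z$, define the \emph{leaf} $\Lambda(z,V)=\xi_z^{-1}(V)$. By \eqref{eq:res}, $K\cap\Lambda(z,V)$ is a tree. We call the leaf \emph{full} when this tree is. Since $K$ is compact, this is a closed condition on $(z,V)$.

\begin{lem}\label{lem:interp}
Let $S\subset\O^e$ be a tree which is full to depth $i$, and let $\ell<d^i$. Let $R$ be an analytic function on $\O^e$ of Gauss norm $1$ whose reduction has degree at most $\ell$. Then $|R|\ge\rho^\ell$ at some point of $S$.
\end{lem}

\begin{proof}
The $d^e$ points of $\bar S$ are cut out by equations of degree $\le d$. Intersect $\{\bar R=0\}$ with $e-1$ general combinations of these equations. By B\'ezout's theorem, the multiplicities of $\bar R$ on $\bar S$ add up to at most $\ell d^{e-1}$, so one of them, say $\ell'$, is at most $\ell/d$. On the corresponding ball of radius $\rho$, the function $R$ has norm at least $\rho^{\ell'}$, and its normalized reduction has degree at most $\ell'$. After $i$ steps we reach a ball meeting $S$ on which $|R|$ is constant and at least $\rho^{\ell/d+\ell/d^2+\cdots}\ge\rho^\ell$.
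\end{proof}

Thus an analytic function vanishing on a full tree is zero. Also, a full tree contains a set of interpolation nodes for polynomials of degree $<\ell$ whose Lagrange polynomials have norm at most $\rho^{-\ell}$. To get one, maximize the Vandermonde determinant over a finite subset that is full to depth $i$.

\section{Consequences of equidistribution}\label{sec:equi}

\subsection{Small subvarieties fill the horseshoe}

\begin{prop}\label{prop:mass}
Let $X$ be a small subvariety of dimension $e$. Then $\mu_X$ is supported in $K$, and for every box $B$ contained in a small enough neighborhood of a point of $K\cap\reg X$,
\[
\mu_X(B)=\frac1{\deg X}\lim_{n\to\infty} d^{-en}\,\#\{\text{boxes of level $n$ in $B$ that meet }X\}.
\]
\end{prop}

\begin{proof}
By \eqref{eq:trunc}, a Berkovich point where $G_v=0$ lies in boxes of all levels, hence in $K$. Let $\mu_n$ be the Monge-Amp\`ere measure on $X$ of the model function \eqref{eq:trunc}. It is atomic, and $\mu_n\to(\deg X)\mu_X$ because these functions converge uniformly to $G_v$.

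The mass of such a measure at a point depends only on the germ of the function there (see \cite{CLD} or \cite[Appendix~A]{DF}). So an atom of $\mu_n$ in $\{|\phi_n|>1\}$ would be an atom of the same mass for all later $\mu_{n'}$. It would give an atom of $\mu_X$ outside $K$, which is impossible.

Hence $\mu_n$ is carried by the boxes of level $n$. If such a box $B'\subset B$ meets $X$, then $X\cap B'$ is a polydisc whose reduction is mapped isomorphically by $\phi_n$ onto an affine subspace. It accounts for one reduced component of degree $1$ of the special fiber, so $\mu_n(B')=d^{-en}$.
\end{proof}

Each box in $B$ contains at most $d^e$ boxes of the next level that meet $X$. So $\mu_X|_B$ is proportional to the uniform measure of a complete $d^e$-ary tree, restricted to a closed set of branches. Let $E\subset K\cap\reg X$ be measurable. By Lebesgue's density theorem, almost every $y\in E$ has the following property: for each $i$, the set $E$ is full to depth $i$ in $X\cap B_n(y)$ for all large $n$. We call such a $y$ a \emph{density point} of $E$.

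\begin{lem}\label{lem:zoom}
Let $X$ be small and let $y\in\reg X$ be a density point of $\supp\mu_X$. Let $V\subset E^u_y$ be the projection of $T_yX$ along $E^s_y$. Assume that the reduction of $T_yX$ projects to a subspace of the first factor $\kappa^N$ of dimension $r=\dim V$.

If $(f^ny,M^n(y)V)\to(w,W)$ along a sequence $n\to\infty$, then $\Lambda(w,W)$ is full, and $K\cap\Lambda(w,W)$ is accumulated by $f^n(\supp\mu_X)$ along this sequence.
\end{lem}

\begin{proof}
Let $z\in\supp\mu_X\cap B_n(y)$ and $z'=[y,z]$. Up to errors $O(\rho^{2n})$, we have $z-y\in T_yX$, $z-z'\in E^s_y$ and $z'-y\in E^u_y$. So $\xi_y(z')$ is within $O(\rho^{2n})$ of $V$, and $f^nz$ is within $O(\rho^n)$ of $\Lambda(f^ny,M^n(y)V)$. All limits of such points $f^nz$ therefore lie in $K\cap\Lambda(w,W)$.

Fix $i$, and put $e=\dim X$. For large $n$ the points $z$ meet $d^{ei}$ boxes of level $n+i$. In a box of level $j\ge n$, the possible pairs $(a_j,a_{-1-j})$ with $a_j$ prescribed lie in an affine space of dimension $e-r$, so there are at most $d^{e-r}$ of them. Hence at least $d^{ri}$ words $a_n\cdots a_{n+i-1}$ occur. The limit points thus form a closed full tree, which must be all of $K\cap\Lambda(w,W)$.
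\end{proof}

\subsection{Periodic subvarieties}

\begin{prop}\label{prop:product}
Let $Z$ be a small subvariety with $f^m(Z)=Z$. Then $\dim Z$ is even, say $2r$. Moreover there is a box $U$, of some level $n_0$, in which $Z$ is smooth, such that $\Sigma=K\cap Z\cap U$ is non-empty and has the following properties.
\begin{enumerate}[(i)]
\item For $z\in\Sigma$ we have $T_zZ=E^u_Z(z)\oplus E^s_Z(z)$, where the summands are $r$-dimensional subspaces of $E^u_z$ and $E^s_z$. The corresponding unstable and stable leaves are full and contained in $Z$.
\item $\Sigma$ is the product of a set of pasts and a set of futures, and $\mu_Z|_\Sigma$ is a product measure with full support.
\end{enumerate}
\end{prop}

\begin{proof}
The measure $\mu_Z$ is $f^m$-invariant. So almost every $z$ is a regular point of $Z$, a density point of $\supp\mu_Z$, and recurrent under $f^{\pm m}$. The space $Df^n(T_zZ)$ is within $O(\rho^{2n})$ of the sum of a subspace of $E^u$ and a subspace of $E^s$. By recurrence $T_zZ$ is itself such a sum, with summands of dimensions $r_u$ and $r_s$.

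Apply Lemma~\ref{lem:zoom} along return times, to $f$ and to $f^{-1}$. The two leaves through $z$ are full and their points in $K$ belong to $\supp\mu_Z$. By Lemma~\ref{lem:interp} they lie in $Z$. These properties are closed, so they hold on $\supp\mu_Z\cap\reg Z$.

Let $U$ be a small box around a point of this set. Projecting to the tangent space and rescaling, we identify $Z\cap U$ with $\O^{r_u}\times\O^{r_s}$. Call \emph{horizontal} the graph of an analytic map $\O^{r_u}\to\O^{r_s}$ with constant reduction, and define \emph{vertical} discs likewise. A horizontal disc and a vertical disc always meet, by Hensel's lemma.

In $U$ the unstable leaves above are horizontal and the stable ones are vertical. Hence $\supp\mu_Z\cap U$ is stable under $[\cdot,\cdot]$, and is the product of two full trees. It meets as many boxes as $Z\cap U$ can, so it equals $\Sigma$. By Proposition~\ref{prop:mass}, for $i,j\ge n_0$ the points of $\Sigma$ with given symbols in $[-i,j)$ form a set of measure $d^{-r_si-r_uj}/\deg Z$, if there are any. This proves (ii). Comparing such a set with its image under a return to $U$, we get $r_u=r_s$.
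\end{proof}

\subsection{Reduction to symmetric subvarieties}\label{ss:double}
For $(z,z')\in\A^{2N}\times\A^{2N}$, the vectors $(x_n,x'_{-1-n})$ satisfy \eqref{eq:rec} with $P\times A^{-1}P$ and $A\times A^{-1}$ in place of $P$ and $A$. Thus $F=f\times f^{-1}$ is itself a H\'enon map, anti-integrable at $v$, and its canonical height at $(z,z)$ is $h(z)$. In these coordinates the exchange of $z$ and $z'$ takes the form
\[
\iota(x_0,x_{-1})=(Jx_{-1},Jx_0),\qquad J \text{ a permutation matrix},\ J^2=1.
\]
It conjugates $F$ to $F^{-1}$ and fixes the diagonal pointwise.

Changing notation, let us call a subvariety $Y$ \emph{symmetric} for a H\'enon map $f$ if $Y\subset\fix(\iota)$ for some $\iota$ of this form with $\iota f\iota=f^{-1}$. On $Y$ we then have $x_{-1-n}=Jx_n$ for all $n$. The heart of the paper is the next result.

\begin{thm}\label{thm:sym}
Let $f$ be anti-integrable at $v$, and let $Y$ be a small symmetric subvariety of dimension $k$. Then $Y$ lies in a periodic, $\iota$-invariant subvariety of dimension $2k$, and the periodic points are Zariski dense in $Y$.
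\end{thm}

We fix such a $Y$, with $k\ge1$, until the end of \S\ref{sec:end}, and write $Y_n=f^n(Y)$. The components of the Zariski closure of $\bigcup_{n\in\Z}Y_n$ form a cycle, of length $m$ say. Let $Z$ be a component containing $Y$.

By a theorem of J.~Bell \cite{Be}, applied to the generic point of $Y$, the set of $n$ for which $Y_n$ lies in a given closed set is the union of a finite set and finitely many two-sided arithmetic progressions. So a closed set of dimension $<\dim Z$ contains only finitely many $Y_n$. In particular $Z$ is the only component containing $Y$, and $\iota(Z)=Z$.

Given $n_i\in m\Z$ with $|n_i|\to\infty$, we can therefore choose $y_i\in Y(\Qb)$ such that $f^{n_i}(y_i)$ leaves every proper subvariety of $Z$ and has height tending to $0$. We can also take the Galois orbit of $y_i$ as close to $\mu_Y$ as we wish. Thus $Z$ is small, and Yuan's theorem gives
\begin{equation}\label{eq:conv}
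f^n_*\mu_Y\longrightarrow\mu_Z\qquad(n\in m\Z,\ |n|\to\infty).
\end{equation}
We take $r$, $U$, $n_0$ and $\Sigma$ from Proposition~\ref{prop:product}. \emph{From now on, points of $Z$ are only iterated a multiple of $m$ times.}

For $y\in K\cap\reg Y$, let $V_0(y)\subset E^u_y$ be the projection of $T_yY$, and let $V_n(y)=M^n(y)V_0(y)$. Since $\delta_{-1}=J\delta_0$ on $T_yY$, these spaces have dimension $k$, and the assumption of Lemma~\ref{lem:zoom} on reductions is satisfied.

\section{Rigidity of the limit foliations}\label{sec:fol}

Let $\mathcal G$ be the Grassmannian of $k$-planes in $\LL_v^N$. It is a compact ultrametric space on which the $M^n(z)$ act by isometries. For $z\in\Sigma$, we say that $V\in\mathcal G$ is \emph{saturated at $z$} if, for every $z'\in\Sigma\cap W^u(z)$, the parallel leaf $\Lambda(z',\Theta_{z,z'}V)$ is full and contained in $Z$. As $\Sigma$ is a product, this is a closed condition on $(z,V)$. Our goal in this section is the following.

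\begin{prop}\label{prop:web}
There are a finite set $\cL$ of $k$-planes in $\kappa^N$, continuous maps $V^L:\Sigma\to\mathcal G$ for $L\in\cL$, and a measurable set $E_0\subset K\cap\reg Y$, such that:
\begin{enumerate}[(i)]
\item $V^L(z)$ is saturated at $z$ and has reduction $L$;
\item if $y\in E_0$ and $f^ny\in U$ with $n\ge0$, then $V_n(y)=V^L(f^ny)$ for some $L\in\cL$;
\item $\mu_Y(E_0\cap f^{-n}U)\to\mu_Z(U)>0$ as $n\to+\infty$.
\end{enumerate}
\end{prop}

\subsection{Recognizing a leaf from its neighbors}
For $z\in\Sigma$, $j\ge n_0$ and a subspace $L\subset\kappa^N$, set
\[
\cT_j(z,L)=\Big\{\bar M^j(z)^{-1}\big(a_j(z')-a_j(z)\big)\bmod L,\quad z'\in K\cap Z\cap C_j(z)\Big\}.
\]
This finite subset of $\kappa^N/L$ depends only on $L$ and the future of $z$. If $f^nz\in\Sigma$ with $n\ge0$, then
\begin{equation}\label{eq:shift}
\cT_j(f^nz,gL)=g\,\cT_{j+n}(z,L),\qquad\text{where } g=\bar M^n(z).
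\end{equation}

\begin{lem}\label{lem:code}
Let $V$ be saturated at $z$, with reduction $L$. For $z'\in\Sigma\cap W^u(z)$, the distance from $\xi_z(z')$ to $V$ is $\rho^j$, where $j\ge n_0$ is the first index such that $\cT_j(z',L)\ne\cT_j(z,L)$. It is $0$ if there is no such index.
\end{lem}

\begin{proof}
Let $\tau:\Sigma\cap W^u(z)\to\Omega^N/V$ be induced by $\xi_z$, so that $|\tau|\le\rho^{n_0}$. We claim that for $w\in\Sigma\cap W^u(z)$,
\begin{equation}\label{eq:code}
\cT_j(w,L)=\Big\{\overline{c^{-j}(\tau(w')-\tau(w))},\quad |\tau(w')-\tau(w)|\le\rho^j\Big\}.
\end{equation}
The inclusion $\subset$ follows from \eqref{eq:res}, since $\Theta_{z,w}$ reduces to the identity. Conversely, if $|\tau(w')-\tau(w)|\le\rho^j$, the leaf through $w'$ meets $C_j(w)$. Being full and contained in $Z$, it has a point in $K\cap Z\cap C_j(w)$, and we may replace $w'$ by that point.

The symbol $a_j$ takes $d^r$ values on $K\cap Z\cap C_j(z)$. A coset of $\bar M^j(z)L$ containing one of these values contains exactly $d^k$ of them: at least that many because the leaves are full, and no more by B\'ezout's theorem. So $\cT_j(z,L)$ has $d^{r-k}$ elements. Since $p\nmid d$, no non-zero translation of $\kappa^N/L$ preserves it.

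Now suppose that $|\tau(z')|\le\rho^j$, and let $\delta$ be the reduction of $c^{-j}\tau(z')$. By \eqref{eq:code}, $\cT_j(z',L)=\cT_j(z,L)-\delta$. If $\delta\ne0$, the two sets differ and $|\tau(z')|=\rho^j$. If $\delta=0$, they agree. In that case the $d^k$ values of $a_j$ on the leaf of $z'$ in $C_j(z)$ are all those in the coset of $a_j(z)$. So this leaf meets $C_{j+1}(z)$, and $|\tau(z')|\le\rho^{j+1}$. The lemma follows by induction on $j$.
\end{proof}

In particular $L$ determines $\Sigma\cap\Lambda(z,V)$, hence $V$ by Lemma~\ref{lem:interp}. \emph{At each point of $\Sigma$ there is at most one saturated plane with a given reduction.}

\subsection{Proof of Proposition~\ref{prop:web}}
Let $\cI$ be the set of $(z,V)\in(K\cap Z)\times\mathcal G$ all of whose forward and backward iterates define full leaves contained in $Z$. It is compact and invariant; write $\cI_z$ for its fibers. By Lemmas~\ref{lem:zoom} and~\ref{lem:interp}, for $\mu_Y$-almost every $y$, all accumulation points of $(f^ny,V_n(y))_{n\ge0}$ lie in $\cI$.

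We first prove an elementary case of the invariance principle for cocycles (compare \cite{Led}). Fix $\e>0$, and let $\cI^\e_z$ be the finite set of open $\e$-balls of $\mathcal G$ meeting $\cI_z$. Its cardinality is constant along orbits, and $\cI^\e_w\subset\cI^\e_z$ for $w$ close to $z$.

Let $z,z'\in\Sigma$ be recurrent in both time directions, with the same past. For a large $n$ such that $f^{-n}z$ is close to $z$, the point $f^{-n}z'$ is close to $z$ as well, and
\[
\cI^\e_{f^{-n}z'}\subset\cI^\e_z=\cI^\e_{f^{-n}z}.
\]
Push forward by $f^n$, let $\e\to0$ and exchange $z$ and $z'$. We obtain $\cI_{z'}=\Theta_{z,z'}\cI_z$. If instead $z$ and $z'$ have the same future, the same argument in forward time with $\e=1$ shows that $\cI_z$ and $\cI_{z'}$ have the same set of reductions, because $\bar M^n(z)=\bar M^n(z')$.

Recall that $\mu_Z|_\Sigma$ is a product measure with full support. By Fubini's theorem, the set of reductions of $\cI_z$ is almost everywhere equal to a fixed finite set $\cL$. Moreover, for almost every $z$, recurrent points are dense in $\Sigma\cap W^u(z)$, so that all elements of $\cI_z$ are saturated.

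By compactness, for every $z\in\Sigma$ and $L\in\cL$ there is a saturated plane $V^L(z)$ with reduction $L$. It is unique, hence continuous in $z$. Put $\cW_z=\{V^L(z),\ L\in\cL\}$. Then $\cW_z=\cI_z$ almost everywhere. By continuity, $M^n(z)\cW_z=\cW_{f^nz}$ whenever $z$ and $f^nz$ are in $\Sigma$.

For $y\in K\cap\reg Y$ and $n\ge0$ with $f^ny\in U$, let $\omega(y)$ be the distance from $V_n(y)$ to $\cW_{f^ny}$. As the cocycle is isometric, it does not depend on $n$. The set $E_0=\{\omega=0\}$ satisfies (ii).

Finally, the points $w\in\Sigma$ for which $\cI_w$ has an element at distance $\ge\e$ from $\cW_w$ form a compact $\mu_Z$-null set. For almost every $y$ with $\omega(y)\ge\e$, the forward orbit of $y$ can accumulate in $U$ only on this set. By \eqref{eq:conv} we get $\mu_Y(\{\omega\ge\e\}\cap f^{-n}U)\to0$. Since $\mu_Y(0<\omega<\e)\to0$ as $\e\to0$, this proves (iii).\qed

\section{Contact of infinite order}\label{sec:contact}

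Proposition~\ref{prop:web} says that the iterates of $Y$ are tangent to certain laminations along a Cantor set. These laminations are not known to be analytic, so we cannot conclude that $Y$ lies in a leaf. The following weaker fact will be enough.

\begin{prop}\label{prop:words}
There exists $\eta>0$ with the following property. For every $\ell\ge2$ there is a constant $C$ and, for every large $n$, a set $E_n\subset K\cap Y$ with $\mu_Y(E_n)\ge\eta$, on which the word $a_n\cdots a_{n'-1}$ takes at most $Cd^{k(n'-n)+kn'/\ell}$ values, for all $n'>n$.
\end{prop}

Given $L\in\cL$ and $z_0\in\Sigma$, define $\theta:\Sigma\to[0,1]$ by $\theta(z)=\rho^j$, where $j$ is the first index with $\cT_j(z,L)\neq\cT_j(z_0,L)$, and $\theta(z)=0$ if there is none. Put
\[
S=\{\theta=0\},\qquad \Pi_z=V^L(z)\oplus E^s_Z(z).
\]
The set $S$ is a product, because $\theta$ depends only on the future. By Lemma~\ref{lem:code}, its \emph{rows} (fixed past) are the traces on $\Sigma$ of leaves $\Lambda(z,V^L(z))$. Its \emph{columns} (fixed future) are the traces of stable leaves of $Z$. All of them are full trees. The next lemma is proved at the end of the section.

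\begin{lem}\label{lem:journe}
For every $\ell\ge2$ there is an analytic germ $\varphi:(Z,z_0)\to(\Omega^{r-k},0)$ such that $|\varphi(z)|=O(|z-z_0|^\ell)$ on $S$, and $d\varphi_{z_0}$ induces an isometry $T_{z_0}Z/\Pi_{z_0}\to\Omega^{r-k}$.
\end{lem}

\subsection{Proof of Proposition~\ref{prop:words}}
We proceed in three steps.

\medskip
\textbf{Step 1}: for small $\lambda\in\rho^\Z$ and $z\in\Sigma$ with $|z-z_0|\le\lambda$, we have
\begin{equation}\label{eq:phi}
\theta(z)\le C\max\{|\varphi(z)|,\lambda^\ell\},\qquad
\big\|d\varphi_z|_{\Pi_z}\big\|\le C\max\{|\varphi(z)|,\lambda^{\ell-1}\}.
\end{equation}

Suppose first that $z\in S$. On each of the two leaves through $z$, in the ball of radius $\lambda$, the map $\varphi$ is a polynomial of degree $<\ell$ up to $O(\lambda^\ell)$, and it is $O(\lambda^\ell)$ on a full tree. By Lemma~\ref{lem:interp} it is $O(\lambda^\ell)$ on these two discs. Cauchy's inequality gives \eqref{eq:phi}.

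In general, Lemma~\ref{lem:code} and fullness give a point $z'\in S\cap W^u(z)$ such that $z-z'$ has norm $\theta(z)$ and its direction does not reduce into $L$. Thus $|\varphi(z)-\varphi(z')|=\theta(z)$, which yields the first inequality. The second follows from the case of $z'$, since $d\varphi$ and $\Pi$ are uniformly Lipschitz along unstable manifolds. (Recall that $V^L$ is constant in the linear charts.)

\medskip
\textbf{Step 2}: let $y$ be a density point of $E_0$. Choose $n_1\ge0$ with $z_0=f^{n_1}y\in U$, and let $L$ be the reduction of $V_{n_1}(y)$. Then
\begin{equation}\label{eq:flat}
\theta(f^{n_1}y')=O(|y'-y|^\ell)\qquad\text{for $y'\in K\cap Y$ close to $y$.}
\end{equation}

By \eqref{eq:phi} it suffices to show that the analytic germ $\psi=\varphi\circ f^{n_1}|_Y$ vanishes to order at least $\ell$ at $y$. Suppose that its order is $q$, with $1\le q<\ell$. For $y'\in E_0$ near $y$, the space $Df^{n_1}(T_{y'}Y)$ lies in $TZ$ and projects onto $V^L$, so it lies in $\Pi$. By \eqref{eq:phi} we get $\|d\psi\|=O(\rho^{qi})$ on $E_0\cap B_i(y)$.

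On the other hand, as $\Omega$ has characteristic zero, some partial derivative of $\psi$ has order exactly $q-1$. By Lemma~\ref{lem:interp} its norm is at least $C^{-1}\rho^{(q-1)i}$ somewhere on $E_0\cap B_i(y)$. This is absurd for large $i$.

\medskip
\textbf{Step 3}: counting words.

Let $\eta=\mu_Z(U)/3$. Choose a set $E\subset E_0$ of density points, with $\mu_Y(E_0\setminus E)<\eta$, on which $n_1$ is bounded and \eqref{eq:flat} is uniform. We also ask that $E$ lie in finitely many small boxes where $Y$ is smooth. For large $n$, the set $E_n=E\cap f^{-n}U$ has measure at least $\eta$.

Let $i=n'/\ell+O(1)$, with a large enough additive constant, and cover $E$ by $O(d^{ki})$ boxes $B_i(y)$ with $y\in E$. By \eqref{eq:flat}, the sets $\cT_j(f^{n_1}y',L)$ for $j<n'$ are the same for all $y'\in E\cap B_i(y)$.

For $y'\in E_n\cap B_i(y)$, the matrix $g=\bar M^{n-n_1}(f^{n_1}y')$ belongs to a fixed finite group, and $gL\in\cL$. By \eqref{eq:shift}, $g$ determines $\cT_j(f^ny',gL)$ for $n_0\le j<n'-n$. Now transport the futures of the points $f^ny'$ with a given $g$ to a single unstable manifold. By Lemma~\ref{lem:code} they lie within $\rho^{n'-n}$ of one $k$-dimensional leaf. So they begin with at most $d^{k(n'-n)}$ words of length $n'-n$.\qed

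\subsection{Proof of Lemma~\ref{lem:journe}}
We adapt the interpolation argument of Journ\'e \cite{Jo}; see \cite{NT} for real Cantor sets. Write $T_{z_0}Z$ as an orthogonal sum $V^L\oplus E^s_Z\oplus V'$. Projecting onto it gives isometric coordinates $(u,s,t)$ on $Z$, centered at $z_0$.

Near $z_0$, the leaves carrying the rows are graphs over $u$ and those carrying the columns are graphs over $s$. They are defined on a ball of fixed radius and uniformly bounded. Put $\lambda=\rho^n$. In $B_n(z_0)$ these graphs have slope at most $\e$, where $\e$ is as small as we please once $n$ is large.

Let $\mathcal P$ be the space of polynomials of degree $<\ell$ in $u$ and of degree $<\ell$ in $s$. Denote by $\|\cdot\|_n$ the Gauss norm on the ball of radius $\lambda$. On the row and on the column of $z_0$ in $B_n(z_0)$, choose interpolation nodes as after Lemma~\ref{lem:interp}. Their futures and pasts define a grid in $S\cap B_n(z_0)$, and also nodes on every row and every column.

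In the coordinates $(u,s)$, all these nodes are within $\e\lambda$ of the positions they would have in an exact product. For small $\e$, interpolation by $\mathcal P$ on the grid is thus uniquely possible, with norm bounded independently of $n$. The same goes for interpolation in degree $<\ell$ on each row and each column.

Let $R_n$ be the interpolant of $t$ on the grid. Write $R_n=R_n'+R_n''$, where $R'_n$ collects the terms of total degree $<\ell$. Let $b_n\ge1$ be the smallest bound for the coefficients of $R_n'$, and $\beta_n=\lambda^{-\ell}\|R''_n\|_n$. On each row or column in $B_n(z_0)$, the function $t-R_n$ differs from a polynomial of degree $<\ell$ by at most
\[
C\lambda^\ell\max\{b_n,\e\beta_n\}.
\]
For $t-R_n'$ this is Taylor's formula, and for $R_n''$ one freezes the variable that is almost constant.

Now $t-R_n$ vanishes on the grid. Interpolating first along the rows of the grid, and then along every column, we obtain
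\begin{equation}\label{eq:err}
\sup_{S\cap B_n(z_0)}|t-R_n|\le C\lambda^\ell\max\{b_n,\e\beta_n\}.
\end{equation}
As $R_{n+1}-R_n$ interpolates $t-R_n$ on the next grid, $\|R_{n+1}-R_n\|_{n+1}$ obeys a bound of the same form. Hence, for some $C_1\ge1$ independent of $n$ and $\e$,
\[
\beta_{n+1}\le\max\{\beta_n,C_1b_n,C_1\e\beta_n\},\qquad
b_{n+1}\le\max\{b_n,C_1\lambda b_n,C_1\lambda\e\beta_n\}.
\]
Once $C_1\e\le1$ and $C_1\lambda\le1$, the sequence $\max\{C_1b_n,\beta_n\}$ is non-increasing, hence bounded. It follows that $\|R'_{n+1}-R'_n\|_{n}=O(\lambda^\ell)$. So $R'_n$ converges to a polynomial $R$ with $\|R-R_n\|_n=O(\lambda^\ell)$.

By \eqref{eq:err}, $\varphi=t-R$ is $O(|z-z_0|^\ell)$ on $S$. Lemma~\ref{lem:interp}, applied on the row and the column of $z_0$, shows that $R$ has no linear term. Thus $d\varphi_{z_0}=dt$.\qed

\section{End of the proof of Theorem~\ref{thm:sym}}\label{sec:end}

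\subsection{From boxes to Hilbert functions}

\begin{lem}\label{lem:det}
Let $X$ be a small subvariety defined over $\LL$. Suppose that $\cN$ boxes of level $j\ge1$ together have $\mu_X$-measure at least $\eta$. Then $H_X(d^j)\le Cj^{2N}\cN$, where $C$ depends only on $f$, $\LL$, $v$ and $\eta$.
\end{lem}

\begin{proof}
Put $H=H_X(d^j)$, so that $\log H=O(j)$. By Lemma~\ref{lem:mono} there are $H$ reduced monomials $R_a$ of weight $\le d^j$ which are linearly independent on $X$. Each is a product of $O(j)$ coordinates of the $x_n$ with $-1-j\le n\le j$. Choose points $z_1,\dots,z_H$, arbitrarily far along a generic sequence in $X$ with heights tending to $0$, such that $\Delta=\det(R_a(z_b))\ne0$.

We apply the product formula to $\Delta$, averaging over the simultaneous Galois conjugates of the $z_b$. By \eqref{eq:green}, the trivial upper bounds for $\log|\Delta|_w$ add up to $O(jH)$ once the heights $h(z_b)$ are small enough.

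At $v$ we can do better. The given boxes contain $\cN'=d^{2N}\cN$ boxes $B$ of level $j+1$. On each $B$, the $R_a$ are integral power series in $2N$ variables of norm at most $\rho$, namely the coordinates of $\phi_j$ recentered in $B$. Order the monomials in these variables by degree; the $i$-th one has degree at least $i^{1/2N}-1$. So if $q_B$ of the points lie in $B$, each minor formed with their $q_B$ columns has norm at most $\rho$ to the power $\frac12q_B^{1+1/2N}-q_B$. By Laplace expansion, we may multiply the trivial bound for $|\Delta|_v$ by all these factors.

A box is a neighborhood of its points in $K$. So by equidistribution, the average of $\sum_Bq_B$ over the conjugates is at least $\eta H/2$. Convexity and the product formula now give
\[
(\eta H/2)^{1+1/2N}\,(\cN')^{-1/2N}=O(jH),
\]
which is the desired bound.
\end{proof}

\subsection{The dimension of $Z$}
For $n\in m\Z$ large, let $X_n$ have minimal degree among the subvarieties of dimension at most $2k$ containing $Y_n$.

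\medskip
\textbf{Step 1}: $\deg X_n=d^{o(n)}$.

Fix $0<\e<1/2$. Take $j\in m\Z$ with $j=\e n+O(1)$, and $\ell>4k/\e$. By Proposition~\ref{prop:words}, the set $f^n(E_{n-j})$ has $\mu_{Y_n}$-measure at least $\eta$ and meets $O(d^{2kj+\e n/2})$ boxes of level $j$. Lemma~\ref{lem:det} gives
\[
H_{Y_n}(d^j)=o\big(d^{(2k+1)j}\big).
\]
By \eqref{eq:hilb}, if $X\supset Y_n$ is a subvariety of dimension $>2k$, then some polynomial of degree at most $d^j$ vanishes on $Y_n$ but not on $X$. Starting from $\A^{2N}$ and cutting repeatedly, we find $\deg X_n\le d^{2Nj}$ for large $n$. Since $\e$ is arbitrary, the assertion follows.

\medskip
\textbf{Step 2}: a subvariety of dimension $<2k$ containing $Y_n$ has degree at least $C^{-1}d^n$.

On $Y$ we have $x_{-1-i}=Jx_i$. By Lemma~\ref{lem:mono}, a polynomial of degree at most $d^{2n}$ agrees on $Y$ with a combination of monomials in $x_0,\dots,x_{2n}$ of degree at most $2N(d-1)$ in each vector. As functions of $f^n(z)$, these monomials have degree at most $4Nd^{n+1}$. Hence
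\[
H_{Y_n}(4Nd^{n+1})\ge H_Y(d^{2n})\ge d^{2kn}/k!,
\]
and we conclude by \eqref{eq:hilb}.

\medskip
\textbf{Step 3}: $\dim Z=2k$.

Step 2 shows that $\dim Z\ge2k$, and that $\dim X_n=2k$ for large $n$. Both $f^m(X_n)$ and $X_{n+m}$ contain $Y_{n+m}$ and have degree $d^{o(n)}$. If they were distinct, a component of their intersection would contradict Step 2. So for large $n$ the $X_n$ are the iterates of a single variety. By Lemma~\ref{lem:growth} their degrees are bounded.

Suppose that $\dim Z>2k$. By \eqref{eq:hilb} there is a $D$ with $H_{Y_n}(D)<H_Z(D)$ for all large $n$. So we can find non-zero functions $R_n$ on $Z$, of degree at most $D$ and defined over $\LL_v$, vanishing on $Y_n$. After normalization, a subsequence converges to some $R\ne0$. By \eqref{eq:conv}, $R$ vanishes on $\supp\mu_Z$. This is impossible, since $\mu_Z$ charges no proper subvariety. Thus $r=k$.

\subsection{Periodic points}
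By \eqref{eq:conv}, the points $y\in K\cap\reg Y$ with $f^ny\in U$ for infinitely many $n>0$ form a set of positive measure. This set is Zariski dense in $Y$. Take such a $y$ and a large such $n$.

By symmetry of $Y$, the map $x_n$ has an injective affine reduction on the disc $Y\cap B_n(y)$, while $x_{n-1}$ has constant reduction. Since $r=k$, we have $V_n(y)=E^u_Z(f^ny)$. Hence $f^n(Y\cap B_{n+n_0}(y))$ is a horizontal disc of $Z\cap U$, in the sense of the proof of Proposition~\ref{prop:product}. In the same way, some $Y_{-n'}$ with $n'>0$ contains a vertical disc.

The two discs meet. So there is a point $y'\in Y\cap B_n(y)$ with $f^{n+n'}y'\in Y$. As $\iota$ fixes $Y$ pointwise,
\[
f^{n+n'}y'=\iota f^{n+n'}y'=f^{-n-n'}y',
\]
and $y'$ is periodic. Thus the periodic points of $Y$ accumulate at $y$, and they are Zariski dense. This completes the proof of Theorem~\ref{thm:sym}.\qed

\section{Special subvarieties and mirrors}\label{sec:special}

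\subsection{Proof of Theorems A and A$'$}
We need a converse to Theorem~\ref{thm:sym}. It holds for every H\'enon map over $\Qb$.

\begin{prop}\label{prop:converse}
A symmetric subvariety $Y$ of dimension $k$ which lies in a periodic subvariety of dimension at most $2k$ is small.
\end{prop}

\begin{proof}
We may assume that $k\ge1$. Let $Z'$ be the Zariski closure of the orbit of $Y$, so that $\dim Z'\le2k$. Let $W\subset\P^{N-1}$ be the set of points at infinity of $Z'$ where $x_{-1}=0$. We claim that $\dim W<k$.

For $n\ge0$ the leading form of $x_n$ is $P_d^{\circ n}(x_0)$. Arguing as in Lemma~\ref{lem:mono}, we see that the leading forms of the reduced monomials in $x_0,\dots,x_{2j}$ span all forms in $x_0$ of degree at most $d^{2j}$. A polynomial whose leading form is non-zero on $W$ is non-zero on $Z'$. So these monomials span on $Z'$ a space of dimension at least $C^{-1}d^{2j(\dim W+1)}$. After composition with $f^{-j}$ they have degree $O(d^j)$, so this dimension is $O(d^{2kj})$. The claim follows.

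Choose a linear map $\pi:\A^N\to\A^k$ with no zero on $W$. The linear forms $(\pi x_0,x_{-1})$ have no common zero at infinity on $Z'$. So the naive height $h_0$ satisfies
\[
h_0(z)\le h_0(\pi x_0)+h_0(x_{-1})+C\qquad\text{on }Z'.
\]
On $Y$ we have $G^+_w=G^-_w$, hence $h_0(f^ny)=d^nh(y)+O(1)$ for $n\ge0$ by \eqref{eq:green}. Taking $z=f^ny$, we get
\[
(d^n-d^{n-1})\,h(y)\le h_0(\pi x_n)+C,\qquad y\in Y(\Qb),\ n\ge1 .
\]
Finally, $f^n$ sends the points at infinity of $Y$ into $W$, so $\pi\circ x_n:Y\to\A^k$ is finite. The preimages of the points whose coordinates are roots of unity are Zariski dense in $Y$, and they have height $O(d^{-n})$.
\end{proof}

We return to the notation of the introduction, and apply Theorem~\ref{thm:sym} and Proposition~\ref{prop:converse} to $F$ and $\Delta_Y$. For $Y$ defined over $\Qb$, they show that the three conditions ``$Y$ is small'', ``$Y$ is special'' and ``the periodic points are dense in $Y$'' are equivalent. This proves Theorem~A$'$, and Theorem~A for subvarieties over $\Qb$.

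Complex subvarieties give nothing more. One with dense periodic points is defined over $\Qb$. If $Y$ is special, spread out $Y$ and $\Gamma$ over a $\Qb$-variety. The general algebraic fibers $Y_b$ are then special, so $K\cap Y_b$ is Zariski dense in $Y_b$. Since $K\subset\LL_v^{2N}$, their Chow points all lie over the fixed local field $\LL_v$. This is possible only if the family is constant, that is, if $Y$ is defined over $\Qb$.\qed

\subsection{Proof of Theorem B}
The argument follows the plane case \cite[\S2]{GZ}. Let $Y$ have dense periodic points, with $0<k<2N$. By Theorem~\ref{thm:sym}, $\Delta_Y$ lies in a subvariety $\Gamma$ of dimension $2k$, invariant under some $F^m$ and under the exchange of the factors.

The closure of the first projection of $\Gamma$ is periodic and contains $Y$, so this projection is dominant. Its fiber over a general periodic point is periodic, of dimension $2k-2N<2N$. Hence this fiber is finite, and $k=N$.

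The largest open set over which the projection is finite and \'etale is non-empty and $f^m$-invariant, so its complement is finite. The complement of a finite set in $\C^{2N}$ is simply connected, and $\Gamma$ is irreducible, so the projection has degree $1$. By Hartogs' theorem, $\Gamma$ is the graph of a polynomial map $\sigma$. The invariance properties of $\Gamma$ mean that $\sigma^2=\mathrm{id}$ and $\sigma f^m\sigma=f^{-m}$. Clearly $Y\subset\fix(\sigma)$.

The set $\fix(\sigma)$ is smooth, and connected by Smith theory, hence irreducible. Let $y\in Y$ be fixed by $f^n$, with $n>0$ a multiple of $m$. The intersection $\fix(\sigma)\cap f^n(\fix(\sigma))$ contains $y$ and consists of fixed points of $f^{2n}$, so it is finite and non-empty. Therefore $\dim\fix(\sigma)\le N$, and $Y=\fix(\sigma)$.\qed

\subsection{Proof of Corollary C}
Outside a finite set $S$ of primes, $A^{\pm1}$ and $P$ are integral, $d$ is a unit, and the reduction of $P$ has $d^N$ simple zeros and none at infinity. If $|t|_v>1$ at a place not above $S$, then $f_t$ is anti-integrable at $v$, with $Q=P$. So Theorem~A applies.

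Call a linear subspace $L$ with $0<\dim L<N$ \emph{rich} if one of its translates contains $d^{\dim L}$ zeros of $P$. By B\'ezout's theorem these zeros span the translate, so there are finitely many rich subspaces. Consider the condition
\begin{itemize}
\item[(R)] for every rich $L$ and every zero $a$ of $P$, the space $DP(a)L$ is not rich.
\end{itemize}
Replacing $P$ by $BP$ with $B\in\GL_N$ does not change its zeros, and (R) holds for general $B$. Being constructible, (R) holds on a dense Zariski open set of maps $P$. For such a $P$ it also holds for the reductions at almost all places, and we enlarge $S$ accordingly.

Suppose that $f_t$ has a periodic subvariety $Z$ with $0<\dim Z<2N$. It is special, hence defined over $\Qb$ and small. Proposition~\ref{prop:product} provides a full leaf $\Lambda(z,V)$ with $0<\dim V<N$. Then both $\bar V$ and $D\bar P(a_0(z))\bar V$ are rich for $\bar P$, which contradicts (R). Hence Theorem~B applies to $f_t$.\qed

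\end{document}
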